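\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{q}[thm]{Question}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cF}{\mathcal F}
\newcommand{\val}{\operatorname{val}}

\title[Fixed-rank bundles on large projective spaces]{Chern classes of fixed-rank vector bundles on large complex projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every rank $r$ and all sufficiently large $m$, we show that a reduced complex $K$-theory class on $\CP^m$ has a rank $r$ representative if and only if its Chern classes vanish above degree $r$. Equivalently, Schwarzenberger's congruences characterize the Chern classes of rank $r$ topological vector bundles on $\CP^m$ for all but finitely many $m$.
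\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The classification of complex topological vector bundles on projective space starts with an existence problem.

\begin{q}\label{q}
Which integers $c_1,\dots,c_r$ are the Chern classes of a rank $r$ bundle on $\CP^m$?
\end{q}

Write $1+c_1z+\dots+c_rz^r=\prod_i(1+\delta_iz)$. Schwarzenberger \cite{Sch} found the necessary conditions
\begin{equation}\tag{$S_m$}
\sum_{i=1}^r\binom{\delta_i}{k}\in\Z\qquad\text{for all }k\le m.
\end{equation}
They say exactly that some $K$-theory class on $\CP^m$ has Chern classes $c_1,\dots,c_r,0,\dots,0$. The remaining obstructions lie in the unstable homotopy groups of $U(r)$ up to degree $2m-2$. For fixed $r\ge 2$ and large $m$ these groups are unknown. We show that they nevertheless impose no further condition.

\begin{thmx}\label{main}
For every $r$ there is an integer $m_0(r)$ such that the following holds for all $m\ge m_0(r)$. A class $h\in\widetilde K^0(\CP^m)$ has a rank $r$ representative if and only if $c_i(h)=0$ for all $i>r$. Equivalently, integers $c_1,\dots,c_r$ are the Chern classes of a rank $r$ bundle on $\CP^m$ if and only if they satisfy $(S_m)$.
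\end{thmx}

Earlier answers to Question~\ref{q} concern small corank $m-r$. The conditions $(S_m)$ suffice for $r\ge m$ \cite{Th}, for rank $2$ on $\CP^3$ and $\CP^4$ \cite{AR}, for rank $3$ on $\CP^5$ \cite{Op1}, and in corank $1$ \cite{Op2}. Hu and Opie \cite{HO} proved that they suffice in corank $2$ when $r$ is odd. Families of rank $2$ bundles in higher dimensions were constructed by Rees \cite{Re} and Smith \cite{Sm}.

On the other hand, Switzer \cite{Sw} showed that $(S_5)$ does not suffice in rank $2$, so Theorem~\ref{main} needs some restriction on $m$. Hu and Opie cite this example as a reason to expect uniform answers only in the metastable range $m\le 2r$. Theorem~\ref{main} gives a uniform answer at the opposite extreme: in each rank, examples like Switzer's occur in only finitely many dimensions. It also shows that, for large $m$, topology places no restriction beyond $(S_m)$ on the Chern classes of algebraic bundles of rank $r$.

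We work one prime $p$ at a time. For large $m$, the conditions $(S_m)$ force the roots $\delta_i$ to gather in small clusters near $\Z_p$. A cluster near $0$ arises from a less concentrated one by multiplying its roots by $p$. We show that this operation multiplies by $p$ the dimension in which a bundle exists. The reason is a relation
\[\gamma(H^p)^k=\gamma(H)^{pk}\,\theta\]
between cohomotopy Euler classes modulo a power of $p$, where $H$ is the Hopf bundle and $\theta$ restricts on a point to a power of $v_1$. Repeating the operation multiplies the obstructions by high powers of $\theta$, which kills their $v_1$-torsion part. Their $v_1$-periodic part is detected by $(S_m)$.

Exchanging copies of $H^p$ for about $p$ times as many copies of $H$ is an idea from the work of Stolz \cite{St} and Meyer \cite{Me} on equivariant maps out of lens spaces; see also \cite{Cr}. The use of exponents to define periodicity operators follows Davis and Mahowald \cite{DM}.

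\begin{rmk}
The proof does not give an explicit value of $m_0(r)$. We do not count the representatives, and we do not address the metastable question posed in \cite{HO}.
\end{rmk}

\subsection{Outline}
Section~\ref{prelim} collects background and sets up the obstruction theory. Section~\ref{structure} contains the structural results. Section~\ref{large} treats the primes $p>r^2+r$, with no restriction on $m$. Section~\ref{small}, the main part of the argument, treats an arbitrary prime. Two computations are deferred to the appendices.

\subsection{Notations and conventions}
\begin{itemize}
\item We fix $r\ge2$ and a prime $p$, and put $Y=Y_r=BU(r)^\wedge_p$. From now on a \emph{bundle} is a map to some $Y_{r'}$, and $K$ is $p$-complete $K$-theory.
\item We write $P=\CP^\infty$ and $P_w=\CP^{w-1}$, so that $P_w$ has $w$ cells. We put $y=H-1$.
\item $\varphi$ denotes the self-map of $P$ or $P_w$ classifying $H^p$, and also pullback along it. Its $j$-fold iterate is $\varphi^j$.
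\item $\cO$ is the ring of integers of $\overline\Q_p$, and $\val(p)=1$.
\item Constants may depend on $p$ and $r$. They are chosen to serve all ranks at most $r$.
\end{itemize}

\section{Preliminaries}\label{prelim}

\subsection{Chern polynomials and fracturing}
The \emph{Chern polynomial} of a bundle is $f=x^r-c_1x^{r-1}+\dots=\prod(x-\delta_i)$. For any monic $f\in\Z_p[x]$ with roots $\delta_i$, put
\[\ell_f=\sum_i(1+y)^{\delta_i}=\sum_k a_ky^k\in\Q_p[[y]],\qquad n(f)=\inf\{k: a_k\notin\Z_p\}.\]
Let $\bar\ell_f$ be the image of $\ell_f$ in $(\Q_p/\Z_p)[[y]]$. If $g$ is an integer-valued polynomial of degree less than $n(f)$, then $\sum g(\delta_i)\in\Z_p$.

Tensoring with $H^a$, $a\in\Z$, translates the roots by $a$ and preserves $n(f)$. Pullback along $\varphi$ multiplies the roots by $p$; we call the resulting polynomial $\varphi f$. Since $\val(\delta-i)\ge\min(J,\val i)$ for $\delta\in p^J\cO$, we have
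\begin{equation}\label{crude}
\val\binom{\delta}{k}\ge-\val\big(\lfloor k/p^J\rfloor!\big)\ge-\frac{k}{p^J(p-1)}\qquad(\delta\in p^J\cO).
\end{equation}
In particular $n(f)\ge p^{J+1}$ if all roots lie in $p^J\cO$.

Call $f$ \emph{split} if its roots lie in $\Z_p$. A split $f$ is the Chern polynomial of a sum of line bundles on $P$.

\begin{lemma}\label{near}
If $f$ is not split, then $n(f)<\infty$. Given $J$, if $n(f)$ is large enough, then every root of $f$ lies in $\Z+p^J\cO$.
\end{lemma}
\begin{proof}
If $n(f)=\infty$, Mahler's theorem extends $g\mapsto\sum g(\delta_i)$ to a measure $\mu$ on $\Z_p$. As $f\mu=0$, it is a combination of point masses at roots in $\Z_p$. Evaluations at distinct points are linearly independent, so $f$ is split. Thus the compact sets $\{f:n(f)>k\}$ decrease to the set of split polynomials. The second assertion follows because its conclusion is an open condition.
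\end{proof}

The next lemma is proved in Appendix~\ref{appA}.

\begin{lemma}\label{round}
There is a constant $J_0$ with the following property. If $f$ is not split and its roots lie in $p^{J_0+i}\cO$, $i\ge0$, then $n=n(f)$ is divisible by $p^i$, $n(\varphi f)=pn$, and
\[\bar\ell_f\equiv\beta y^{n}\pmod{y^{n+p^i}}\qquad\text{for some }\beta\in\Q_p/\Z_p.\]
\end{lemma}

We will prove the following local statement.

\begin{thm}\label{local}
There is an integer $N(p,r)$, equal to $0$ when $p>r^2+r$, such that every non-split $f$ of degree $r$ with $n(f)\ge N(p,r)$ is the Chern polynomial of a bundle on $P_{n(f)}$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{main}, assuming Theorem~\ref{local}]
Necessity and the case $r=1$ are clear. Let $m\ge r$ exceed every $N(p,r)$, and let $h$ have no Chern classes above degree $r$. If $f\in\Z[x]$ is its Chern polynomial, the Chern character gives $h+r\equiv\ell_f$ modulo $y^{m+1}$. So $n(f)>m$ at each prime, and $f$ is realized by a map $\CP^m\to BU(r)^\wedge_p$ for each $p$.

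The Chern classes identify the rationalizations of $BU(r)$ and of $\prod_pBU(r)^\wedge_p$ with products of Eilenberg--Mac Lane spaces. Our maps are therefore compatible with the rational map given by $f$. The arithmetic square \cite{MP} yields a rank $r$ vector bundle with Chern polynomial $f$. Its reduced $K$-theory class is $h$, since Chern classes detect $\widetilde K^0(\CP^m)$.
\end{proof}

\subsection{Periodic homotopy of unitary groups}
Odd spheres, and hence unitary groups, have $H$-space exponents \cite{DM}. That is, for some power $q_0$ of $p$, the $q_0$-th power map of the identity component of $\Omega^{2r+1}Y$ is null.

Let $\Phi$ be the height one Bousfield--Kuhn functor \cite{Ku}, and put $\cF=\cF_r=\Phi Y_r$. This $K(1)$-local spectrum is annihilated by $q_0$. Stabilization induces $\iota\colon\cF\to K$. We use Bousfield's computation for $SU(r)$ in the following form.

\begin{thm}[\cite{Bo99,Bo05}]\label{bousfield}
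We have $K^1(\cF)=0$ and $K^0(\cF)=\widetilde K^0(\CP^{r-1})/\operatorname{im}\psi^p$, a finite group. For $p\nmid i$, the class $H^i-1$ corresponds to $i^{-1}\psi^i\iota$. The fiber sequence $\cF_{r-1}\to\cF_r\to\Sigma\Phi S^{2r-1}$ is short exact in $K$-theory, and the sphere contributes the cyclic subgroup of order $p^{r-1}$ generated by $y^{r-1}$.
\end{thm}

So $K_*\cF$ lies in odd degrees, $K_{-1}\cF$ is Pontryagin dual to $K^0(\cF)$, and each $\pi_i\cF$ is finite.

\subsection{Lifting calculus}
Suppose $8r\le A\le B\le 3A/2$. The fibration $\tau_{\le B}Y\to\tau_{<A}Y$ is in the stable range, so it is a torsor under a parametrized spectrum $\cY$. The fiber of $\cY$ has homotopy groups $\pi_iY$ for $A\le i\le B$, and it is annihilated by $q_0$.

For a bundle $\rho$ on $P_w$ and a virtual complex vector bundle $\xi$ of dimension $n$, define
\[G_w(\xi)=G_w(\xi;\rho)=\pi_{-1}\Gamma(P_w;\,S^{-\xi}\wedge\cY_\rho),\]
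where $\Gamma$ denotes the spectrum of sections. This finite group depends only on degrees $2n-2$ through $2n+2w$, so the choice of $[A,B]$ is immaterial. We apply an operation changing $\dim\xi$ by $d$ only when $n\ge100(r+w+|d|)$. It then takes place within a single range $[A,B]$. Iterates are formed one step at a time.

A class in the twisted cohomotopy group $\pi_0\Gamma(P_w;S^\zeta)$ acts as a map $G_w(\xi)\to G_w(\xi-\zeta)$. Examples are the Euler classes $\gamma(\zeta)$ of vector bundles. Put $t=\gamma(H)$ and $\epsilon=\gamma(H^p)$. There is a long exact sequence containing
\begin{equation}\label{gysin}
G_w(\xi+uH)\xrightarrow{\,t^u\,}G_{u+w}(\xi)\longrightarrow G_u(\xi).
\end{equation}

Now let $\xi$ be an actual vector bundle on $P$, with sphere bundle $S(\xi)$. For example, $S(nH)\simeq P_n$. Let $V$ be a bundle on $S(\xi)$. Since $S(\xi)\to P$ is $(2n-1)$-connected, $V$ determines a bundle $\rho$ on $P_w$. For $A<2n$, its image in $\tau_{<A}Y$ extends uniquely over $P$. We obtain a $\cY$-torsor on $P$ with a section on $S(\xi)$, that is, a class $o(V)\in\pi_{-1}\Gamma(P;S^{-\xi}\wedge\cY)$. Let $o_w(V)\in G_w(\xi;\rho)$ be its restriction.

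\begin{lemma}\label{lift}
\begin{enumerate}
\item The classes $o_w$ are natural for pullback along $\varphi$, for Whitney sum, and for tensoring with a line bundle.
\item If $\xi=\xi_0\oplus\zeta$, then $o_w(V|S(\xi_0))=\gamma(\zeta)o_w(V)$.
\item If $o_{u+w}(V)=t^ux$ with $x\in G_w(\xi+uH)$, then $V$ extends to a bundle $V'$ on $S(\xi\oplus uH)$ with $o_w(V')=x$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first two statements follow from the construction. For the third, the map $t^u$ in \eqref{gysin} and its analogue over $P$ have the same cofiber, the sections over $P_u$. They therefore form a cartesian square. Hence $o(V)=t^uo'$ for a class $o'$ over $P$ restricting to $x$. This extends the section of the torsor over $S(\xi\oplus uH)$, with class $o'$. The new cells have dimension at most $B$, so the extension lifts to $Y$.
\end{proof}

\subsection{Periodicity operators}
Let $q$ be a power of $p$, with $q\ge8$ if $p=2$. Let $R_q$ be the mod $q$ Moore spectrum, with boundary map $\partial\colon R_q\to S^1$ and Bockstein $\delta\colon R_q\to\Sigma R_q$. It has a unital homotopy commutative product for which $\delta$ is a derivation, and this product is homotopy associative unless $q=3$ \cite{AT,Oka}. Outside Appendix~\ref{appB} we assume $q\ge p^3$.

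Suppose $q$ annihilates the parametrized spectrum $\cY_\rho$ over $P_w$, for every range $[A,B]$. By induction on cells, this is automatic if $q\ge q_0^w$. Then reduction mod $q$ identifies $G_w(\xi)$ with the kernel of $\delta$ in the corresponding group for $\cY_\rho\wedge R_q$. So every twisted $R_q$-cohomology class with zero Bockstein acts on the groups $G_w$. These operators are natural and commute with one another.

A \emph{periodicity element} is a class $v\in\pi_{2d}R_q$, $d>0$, with $\delta v=0$, whose $K$-theory Hurewicz image is the $d$-th power of the Bott class. It acts as $G_w(\xi)\to G_w(\xi+d)$. The reduction of a periodicity element to a smaller modulus is again one. By \cite{HS}, any two of them have a common power, so the same holds for their operators wherever both are defined. By the defining property of $\Phi$,
\[v^{-1}G_w(\xi;\rho)=\pi_{-1}\Gamma(P_w;S^{-\xi}\wedge\cF_\rho).\]
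The following is proved in Appendix~\ref{appB}.

\begin{prop}\label{euler}
For each $q$ there are a power $k$ of $p$ and a class $\theta\in\pi_0\Gamma(P;S^{kH^p-pkH}\wedge R_q)$ with $\delta\theta=0$ such that:
\begin{enumerate}
\item $\epsilon^k=t^{pk}\theta$;
\item the restriction $v$ of $\theta$ to a point is a periodicity element;
\item there is a constant $\kappa$ such that, for all $w$ and $b$, the class $\theta^{\kappa(w+b)}$ is divisible by $v^b$ on $P_w$.
\end{enumerate}
Given one value of $w$, we can also arrange that $\theta=vU$ on $P_w$, where $U$ is a cohomotopy class twisted by a virtual bundle of dimension $0$.
\end{prop}

Finally, write $x\in G_w(\xi)$ as $\partial\bar x$ for a mod $q$ class $\bar x$, and define
\[e(x)=q^{-1}\iota(\bar x)\in(\Q_p/\Z_p)[y]/y^w\]
using stabilization and the Thom isomorphism. This is well defined because the integral $K$-theory is torsion-free. We have $e(vx)=e(x)$ and $e(\gamma(H^a)x)=((1+y)^a-1)e(x)$. If $V$ is a bundle on $P_n$ with Chern polynomial $f$, then
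\begin{equation}\label{einv}
y^ne(o_w(V))\equiv\pm\bar\ell_f\pmod{y^{n+w}}.
\end{equation}
Indeed, the $K$-theory class of $V$ extends over $P$ as $\sum_{k<n}a_ky^k$, while $V$ itself extends rationally, with class $\ell_f$. These give an integral and a rational nullhomotopy of $\iota o_w(V)$, and the $e$-invariant is their difference. For $w=1$ this argument applies to the usual obstruction in $\pi_{2n-1}Y$, for every $n>r$.

\section{Preliminary results}\label{structure}

\subsection{Multiplying the dimension by $p$}
Fix $q>q_0$, and take $k,\theta$ as in Proposition~\ref{euler}. Call a bundle $\rho$ \emph{mild on $P_w$} if $q_0$ annihilates $\cY_\rho$ over $P_w$, for every range $[A,B]$. Mildness is preserved by $\varphi$.

\begin{lemma}\label{mild}
\begin{enumerate}
\item If $p^c$ kills $\pi_iZ$ for all $i\ge2$, then every map $P_w\to Z$ becomes null after composing with $\varphi^{cw}$. In particular, for $j$ large in terms of $w$, every bundle $\varphi^j\rho$ is mild on $P_w$.
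\item If $k\mid w$ and a bundle $\rho$ on $P_{(p+1)w}$ is mild on $P_w$, then $\varphi\rho$ is mild on $P_{pw}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), if a map is null on $P_i$, then $\varphi^c$ multiplies its class on the next cell by $p^{ci}$. Apply this to the classifying space of automorphisms of the fiber of $\cY$.

For (2), the analogue of \eqref{gysin} for endomorphisms of $\cY_\rho$ gives $q_0=t^wz$ over $P_{pw}$. Pulling back gives $q_0=\epsilon^w\varphi z$. By Proposition~\ref{euler}(1), $\epsilon^w$ is divisible by $q$ on $P_{pw}$. So $q_0=qz'$ in the endomorphism ring of $\cY_{\varphi\rho}$. Since $p$ is nilpotent in this ring, $1-(q/q_0)z'$ is a unit, and $q_0=0$.
\end{proof}

\begin{prop}\label{frob}
Let $k\mid n$ and $n\ge400(r+w+pk)$. Let $V$ be a bundle on $P_n$ such that $\varphi V$ is mild on $P_{w+pk}$. Then there is a bundle $V'$ on $P_{pn}$ that agrees with $\varphi V$ on $P_{n-k}$ and satisfies
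\[o_w(V')=\theta^{n/k}\,\varphi(o_w(V)).\]
\end{prop}
\begin{proof}
Pulling back $S(nH)\to P$ along $\varphi$ turns $V$ into a bundle on $S(nH^p)$, with class $\varphi(o_w(V))$. We replace $kH^p$ by $pkH$ a total of $n/k$ times. Given a bundle $V_1$ on $S(\xi_0\oplus kH^p)$ at some stage, we have
\[o_{w+pk}(V_1|S(\xi_0))=\epsilon^ko_{w+pk}(V_1)=t^{pk}\,\theta\,o_w(V_1).\]
By Lemma~\ref{lift}(3), $V_1|S(\xi_0)$ extends over $S(\xi_0\oplus pkH)$ with class $\theta\,o_w(V_1)$. As $\dim\xi_0\ge n-k$, the induced bundle on $P_{n-k}$ never changes.
\end{proof}

\subsection{Detecting and bounding torsion}

\begin{lemma}\label{uniform}
Fix $w$, $N$ and a periodicity element $v$. There is an integer $b$ such that $v^b$ kills all $v$-power torsion in $G_w(\xi;\rho)$, for every $\xi$ with $\dim\xi\le N$ and every $\rho$ for which $v$ acts.
\end{lemma}
\begin{proof}
We prove this for the groups in both parities, together with a second claim: above a dimension independent of $\xi$ and $\rho$, they surject onto their localizations. For $w=1$ both claims follow from the finiteness of $\pi_iY$ and $\pi_i\cF$.

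In general, \eqref{gysin} gives an exact sequence $C'\to A\to G\to C\to A'$ whose outer terms satisfy both claims. A class in $v^{-1}G$ has image in $v^{-1}C$ represented in bounded dimension. A bounded power of $v$ kills the boundary of this representative, which then lifts to $G$. Correcting by a class from $A$ proves surjectivity.

If $x\in G$ is torsion, a bounded power of $v$ times $x$ comes from some $a\in A$. In the localization, $a$ comes from $C'$. After a further bounded power of $v$ we can subtract a class from $C'$ to make $a$ torsion, and then a bounded power kills it.
\end{proof}

\begin{lemma}\label{detect}
Let $x\in v^{-1}G_w(\xi;\rho)$.
\begin{enumerate}
\item If $p$ or $r$ is odd and $e(x)=0$, then $x=0$.
\end{enumerate}
Suppose instead that $p=2$ and $r$ is even. There is a power $L$ of $2$, depending only on $r$, with the following property. If $L\mid c_1(\rho)$ and $x$ vanishes on $P_1$, then $x$ vanishes on $P_{w-1}$ in each of these cases:
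\begin{enumerate}\setcounter{enumi}{1}
\item $e(x)=0$;
\item $\xi=nH$, $L\mid n+w-1$, and $e(x)\equiv0\pmod{y^{w-1}}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal G$ be the spectrum of maps to $\cF$ from a finite spectrum $X$ with even cells. Its $K$-homology lies in odd degrees. By Theorem~\ref{bousfield}, the classes $\psi^i\iota$ span $K^0(\cF)$. So an element of $\pi_{-1}\mathcal G$ with zero $e$-invariant has zero Hurewicz image in $K_{-1}\mathcal G$.

Consider the spectral sequence $H^*(\Z_p^\times;K_*\mathcal G)\Rightarrow\pi_*\mathcal G$. It is concentrated on the lines $0$ and $1$ if $p$ is odd, or if $K_*\mathcal G$ is cohomologically trivial for $\{\pm1\}$. In either case $\pi_{-1}\mathcal G$ is the group of invariants in $K_{-1}\mathcal G$, and $e$ is injective.

At $p=2$, cohomological triviality holds in two situations. One is that $r$ is odd, since then $\widetilde K^0(\CP^{r-1})$ is free over $\Z_2[\{\pm1\}]$ and $\psi^2$ is injective. The other is that $X$ is an even suspension of $\CP^2$, since then $K^0(X)$ is free. Statement (1) follows by using \eqref{gysin} one cell at a time.

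For (2) and (3), choose $L$ so that $\cF_\rho\to K$ is constant over $\CP^1$, using Lemma~\ref{mild}(1). Number the cells of $P_w$ from $0$ to $w-1$. The cells $j,j+1$ of the Thom spectrum form a suspension of $\CP^2$ when $c_1(\xi)+j$ is odd. We use \eqref{gysin} on these pairs, starting at $j=0$ or $j=1$. At most the last cell is left over, which proves (2).

In case (3) the last two cells form a pair, and we reduce to $x$ supported on that pair. Put $n'=n+w-1$. The Hurewicz image of $x$ is then an invariant $z\in K_{2n'-1}\cF$ on the top cell. It suffices to show that $z$ comes from $\pi_{2n'-1}\cF$.

Let $\beta=\langle z,\iota\rangle\in\Q_2/\Z_2$. The pairing of $z$ with $H^i-1$ is $0$ for even $i$. For odd $i$ it is $i^{n'-1}\beta$, which equals $\beta/i$ if $L$ is large. So $z$ pairs with $y^j$ to give $\pm S_j\beta$, where
\[S_j=\sum_{i\text{ odd}}\frac1i\binom ji,\qquad S_j-S_{j-1}=\frac{2^{j-1}}{j}.\]
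Since $y^r=0$, we have $S_r\beta=S_{r+1}\beta=0$. Hence $2^r\beta=0$ and $2rS_{r-1}\beta=0$. Thus $2r$ kills the image $\bar z$ of $z$ in $K_{2n'-1}\Sigma\Phi S^{2r-1}\cong\Z/2^{r-1}$.

For large $L$, the invariants of this cyclic group are the elements killed by $4r$. If $r\ge6$, then $\val(4r)\le r-1$, so $\bar z$ is twice an invariant. It is then a Hurewicz image, by the transfer for $\{\pm1\}$. If $r=2$ or $4$, the whole group consists of Hurewicz images. Indeed, it is generated by the $8$-periodic family of $\nu'\in\pi_6S^3$ or $\sigma'\in\pi_{14}S^7$. These classes stabilize to $2\nu$ and $2\sigma$ \cite{To}, so their complex $e$-invariants have orders $2$ and $8$.

Choose a homotopy class with Hurewicz image $\bar z$. As $r-1$ is odd, its boundary lies in $\pi_{2n'-2}\cF_{r-1}=H^1(\Z_2^\times;K_{2n'-1}\cF_{r-1})$, and is the connecting homomorphism applied to $\bar z$. This vanishes because $\bar z$ lifts to the invariant $z$. So the class lifts to $\cF_r$. The Hurewicz image of the lift differs from $z$ by an invariant of $K_*\cF_{r-1}$, which is also a Hurewicz image.
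\end{proof}

\section{Computations at large primes}\label{large}

In this section $p>r^2+r$. We need bounds independent of $p$, and we obtain them from the unstable Adams filtration.

Let $\cdots\to Y^2\to Y^1\to Y^0=*$ be the mod $p$ Bousfield--Kan tower of $Y$ \cite{BK}, with limit $Y$. Let $F^s$ be the fiber of $Y\to Y^s$. Each map $Y^{s+1}\to Y^s$ is a principal fibration whose fiber $K_s$ is a simplicial $\F_p$-vector space. The tower is compatible with products. Comparison with the Bockstein tower defines Chern classes mod $p^s$ on $Y^s$. For $j\le r$, a generator of $\pi_{2j}Y$ has unit $c_j$, and $p^s$ times it lifts to $F^s$.

The cohomology of $Y$ is polynomial, with trivial Steenrod action on indecomposables. So the $E_2$-term of the tower is the sum of those of $S^1,S^3,\dots,S^{2r-1}$, shifted by one degree \cite{Bo70,BK2}. We need only the upper edge of the $E_2$-term of an odd sphere \cite{HM,Mi}. In filtration $s\ge1$ and in odd stems below $2(p-1)(s+1)-1$, it vanishes except in stem $2(p-1)s-1$. There it is $\Z/p$, generated by $\alpha_s$, unless the sphere is $S^1$.

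Call $f$ \emph{$s$-approximable} if some map $g\colon P\to Y^s$ has the Chern classes of $f$ modulo $p^{s-1}$. Every $f$ is $1$-approximable.

\begin{lemma}\label{edge}
Let $f$ be $s$-approximable and let $n\le\min(n(f),(p-1)s+2r)$. Then $g$ can be chosen so that $g|P_n$ lifts to a bundle with the Chern classes of $f$. If $n=n(f)$, then $n\le(p-1)s+r$.
\end{lemma}
\begin{proof}
Suppose we have a lift on $P_i$, where $i\le n$. The next obstruction lies in $\pi_{2i-1}F^s$. We may alter $g$ by $H^{2i}(P,P_i;\pi_{2i}K_{s-1})$, so only its class in
\[D^s=\operatorname{im}(\pi_{2i-1}F^s\to\pi_{2i-1}F^{s-1})\]
matters. The $E_2$-term vanishes in this degree above filtration $s$, and $\operatorname{holim}_{s'}F^{s'}=*$. So $D^s$ embeds in $E_2^s$.

Thus $D^s=0$ unless $i=(p-1)s+j$ with $2\le j\le r$. In that case it is generated by $S^{2i-1}\xrightarrow{\alpha_s}S^{2j}\to Y$, whose $e$-invariant has order $p$. By \eqref{einv}, the obstruction vanishes if $i<n(f)$. It cannot vanish if $i=n(f)$, which gives the last assertion.

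When $i\le r$, the extension has the right $c_i$ modulo $p^{s-1}$. We correct it by an element of $\pi_{2i}F^{s-1}$ and alter $g$ by the image of that element in $\pi_{2i}K_{s-1}$.
\end{proof}

In particular, the Chern classes of approximations obey the usual formulas. Products and integer translates of $s$-approximable polynomials are therefore $s$-approximable, in total degree at most $r$.

\begin{lemma}\label{raise}
In the situation of Lemma~\ref{edge}, if $n>r$, then $\varphi f$ is $(s+n)$-approximable.
\end{lemma}
\begin{proof}
Put $X_i=S(iH^p)$, so that $X_0=\emptyset$. Pullback gives a bundle $V$ on $X_n$, an extension $g_n\colon P\to Y^s$, and homotopies on $X_n$ between the Chern classes of $V$ and of $\varphi f$. Any map $P\to Y^S$ extending $V|X_i$ then has difference classes in $H^{2j}(P,X_i;\Z/p^S)$, $j\le r$, comparing its Chern classes with those of $\varphi f$. They vanish for $g_n$, being pulled back from $H^{2j}(P,P_n)=0$.

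Suppose $g_{i+1}\colon P\to Y^S$ extends $V|X_{i+1}$ and has zero difference classes. The map $H^*(P,X_{i+1};\F_p)\to H^*(P,X_i;\F_p)$ is multiplication by $c_1(H^p)=0$. So $g_{i+1}$ lifts to $Y^{S+1}$ relative to $X_i$. The new difference classes are divisible by $p^S$. We remove them, in order of increasing $j$, by acting with $H^{2j}(P,X_i;\pi_{2j}K_S)$. This defines $g_i$, and $g_0$ is the required map.
\end{proof}

With Lemma~\ref{edge}, the next result proves Theorem~\ref{local} for $p>r^2+r$.

\begin{prop}
Every non-split $f$ is $s$-approximable for some $s\ge1$ such that
\[n(f)\le(p-1)s+r\qquad\text{and}\qquad\val a_k\ge\min\Big(0,\ s-1-\frac{k}{p-1}\Big)\ \text{ for all }k.\]
\end{prop}
\begin{proof}
We use induction on the degree, and then on the largest $D$ such that all roots lie in one class $a+p^D\cO$ with $a\in\Z$.

\emph{Case 1: $f$ does not split mod $p$.} Take $s=1$. The valuation bound is \eqref{crude}. If $n(f)>p-1+r$, the integer-valued polynomials $x^j(x^p-x)/p$ give $\sum_i\delta_i^j(\delta_i^p-\delta_i)\equiv0$ mod $p$ for $0\le j<r$. All multiplicities are less than $p$. By the Vandermonde determinant, every root then reduces into $\F_p$, a contradiction.

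\emph{Case 2: $f$ splits mod $p$ with at least two distinct roots.} Write $f=\prod f_a$ by Hensel's lemma. Let $s$ be the least of the values attached to the non-split factors, attained by $f_a$. Then $f$ is $s$-approximable and satisfies the valuation bound. Choose $u\in\Z_p[x]$ of degree less than $r$ that is $1$ modulo $f_a$ and $0$ modulo the other factors. Then $\ell_{f_a}=u\big((1+y)\frac d{dy}\big)\ell_f$. So $n(f)\le n(f_a)+r\le(p-1)s+2r$, and Lemma~\ref{edge} gives the required bound.

In the remaining cases we translate so that $f\equiv x^r$ mod $p$.

\emph{Case 3: $f=\varphi f'$.} Let $s'$, $n'=n(f')$ and $a'_k$ belong to $f'$. By Lemma~\ref{raise}, $f$ is $s$-approximable for $s=s'+n'$. The coefficient of $y^l$ in $((1+y)^p-1)^k$ has valuation at least $(pk-l)/(p-1)$. So a non-integral $a_k'$, which has $k\ge n'$, contributes to $a_l$ a term of valuation at least $s'-1+k-l/(p-1)$. This proves the valuation bound. For $l=pn'$ and $k>n'$, the last expression is at least $-r/(p-1)>-1$. Hence $a_{pn'}\equiv a'_{n'}$ modulo $\Z_p$, and $n(f)\le pn'\le(p-1)s+r$.

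\emph{Case 4: $\val c_j<j$ for some $j$.} Among such $j$, choose one with $\val c_j$ least, and put $s=\val c_j+1\le j$. Deleting all coefficients with $\val c_i<i$ gives a polynomial $\varphi f'\equiv f$ modulo $p^{s-1}$. By Lemma~\ref{raise} with $n=r+1$, it is $(r+2)$-approximable. So $f$ is $s$-approximable. By \eqref{crude}, $\varphi f'$ satisfies the valuation bound. So does $f$, because $k!\,a_k$ is an integer polynomial in the $c_i$.

Newton's identities show that $\sum\delta_i^j$ has valuation $s-1$. Every root has valuation at least $1/r$, so power sums of degree at least $p$ are divisible by $p^r$. Therefore the sum of $x^{j-s}((x^p-x)/p)^s$ over the roots is not integral. This polynomial is integer-valued, so $n(f)\le(p-1)s+j$.
\end{proof}

\section{Computations at small primes}\label{small}

Now $p$ is arbitrary. We first treat a single cluster of roots, and then combine clusters by induction on the rank.

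\subsection{A single cluster}

\begin{prop}\label{catch}
Given $M$ and $w_*$, there is an integer $j_*$ with the following property. Suppose the roots of $f$ lie in $p^{J_0}\cO$ and $n(f)\le M$. Then for some $j\le j_*$, the polynomial $\varphi^jf$ is the Chern polynomial of a bundle on $P_{n(\varphi^jf)}$ that is mild on $P_{w_*}$.
\end{prop}
\begin{proof}
Fix $q>q_0$ and $k,\theta,v,\kappa$ as in Proposition~\ref{euler}. Let $w_0$ be a power of $p$ exceeding $w_*$, $k$, $r$ and $L$. Let $i_0=10^4p^2k\kappa$. Say that a polynomial has property $C(i,w)$ if it is the Chern polynomial of a bundle on $P_{iw}$ that is mild on $P_{4pw}$.

\emph{Claim.} Let $i\ge i_0$, $w_0\mid w$, and let $g$ have roots in $w_0\cO$. If $g$ has property $C(i+1,w)$ and $(i+2)w\le n(g)$, then $\varphi^jg$ has property $C(i+2,p^jw)$, for some $j$ depending only on $i$ and $w$.

Let $V$ be the restriction to $P_{iw}$ of the given bundle. Then $o_1(V)=0$, and $e(o_{2w}(V))=0$ by \eqref{einv}. So $o_{2w}(V)$ is $v$-power torsion. This follows from Lemma~\ref{detect}(1), or from Lemma~\ref{detect}(3) applied to $o_{2w+1}(V)$. By Lemma~\ref{uniform},
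\begin{equation}\label{tors}
v^bo_{2w}(V)=0
\end{equation}
for some $b$ depending only on $i$ and $w$.

By Lemma~\ref{mild}(2), $\varphi V$ is mild on $P_{4p^2w}$. Proposition~\ref{frob} gives a bundle $V'$ on $P_{ipw}$, mild on $P_{4p^2w}$, with
\[o_{2pw}(V')=\theta^{iw/k}x,\qquad x=\varphi(o_{2pw}(V)).\]
By \eqref{tors} and \eqref{gysin}, $v^bo_{2w+2pw}(V)=t^{2w}z$ for a class $z$ on $P_{2pw}$. Restricting and pulling back gives $v^bx=\epsilon^{2w}\varphi z$. This is zero, because $\epsilon^{2w}$ is divisible by $q$ on $P_{2pw}$. So \eqref{tors} holds for $(V',pw)$ with the \emph{same} $b$.

Repeat this step until $w\ge b$, and then perform it once more. By Proposition~\ref{euler}(3), $\theta^{\kappa(2pw+b)}$ is divisible by $v^b$ on $P_{2pw}$, so it kills $x$. Our choice of $i_0$ ensures that this computation fits in one range $[A,B]$, and that $\kappa(2pw+b)\le iw/k$. Hence $o_{2pw}(V')=0$, and $V'$ extends over $P_{(i+2)pw}$. This proves the claim.

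The fiber of the Chern class map $Y\to\prod_{l\le r}K(\Z_p,2l)$ has finite homotopy groups. So each obstruction to realizing $f$ on a fixed projective space is killed by a bounded iterate of $\varphi$. Together with Lemma~\ref{mild}(1), this gives an integer $j_0$, independent of $f$, such that $\varphi^{j_0}f$ has property $C(i_0+1,w_0)$. We may assume $w_0\mid p^{j_0}$. By Lemma~\ref{round}, $n(\varphi^jf)=p^jn(f)$ for all $j$. We apply the claim until the first index reaches $p^{j_0}n(f)/w_0$. This takes a number of steps bounded in terms of $M$ and $w_*$.
\end{proof}

\subsection{Combining clusters}
When bundles for several clusters are added, their leading obstructions can cancel in $K$-theory. To see that they also cancel in homotopy, we need to keep track of more than existence.

Say that $x\in G_w(\xi)$ has \emph{origin at most $N$} if $x=v^bx'$ for some $b\ge0$ and some $x'\in G_w(\xi')$ with $\dim\xi'\le N$. Periodicity operators have common powers, so changing $v$ changes the origin by a bounded amount. The next result completes the proof of Theorem~\ref{local}.

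\begin{thm}\label{induct}
Given $w$ and a periodicity element modulo $q>q_0^w$, there is an integer $N$ with the following property. Every non-split $f$ of degree $r$ with $n(f)\ge N$ is the Chern polynomial of a bundle $V$ on $P_{n(f)}$ such that:
\begin{enumerate}
\item $o_w(V)$ has origin at most $N$;
\item if the roots of $f$ lie in $p^{N+j}\cO$, then $V|P_w$ is a pullback along $\varphi^j$.
\end{enumerate}
\end{thm}
\begin{proof}
We use induction on $r$, noting that polynomials of degree $1$ are split. Below, \emph{bounded} means bounded independently of $f$.

Choose $k$ and $\theta$ as in Proposition~\ref{euler}, with $\theta=vU$ on $P_w$. Choose $J_1$ so large that $k\mid p^{J_1-1-J_0}$, that $p^{J_1}\ge400(r+w+pk)$, and that pullbacks along $\varphi^{J_1-1}$ are mild on $P_{w+pk}$. Let $D(f)$ be the largest $D$ such that all roots of $f$ lie in one class $a+p^D\cO$ with $a\in\Z$. In Steps 1--3 we assume that $D(f)<J_1$ and that $n(f)$ exceeds a large constant $M$.

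\emph{Step 1: separating the clusters.} Choose $J_1<J_2<\dots<J_{r+1}$, each large enough in terms of its predecessor for the uses below. By Lemma~\ref{near}, we may assume that all roots lie in $\Z+p^{J_{r+1}}\cO$. The partitions of the roots modulo $p^{J_s}\cO$ refine one another and have between $2$ and $r$ parts. So they agree at two consecutive scales $J<J'$. We can therefore write
\[f(x)=\prod_i f_i(x-a_i).\]
Here the integers $a_i$ are distinct modulo $p^J$, and $f_i\in\Z_p[x]$ has degree $r_i<r$ and roots in $p^{J'}\cO$.

Put $W=rp^J+w+pk$ and $n=\min n(f_i)$, and let $I$ be the set of indices attaining the minimum. As $J'$ is large in terms of $W$, Lemma~\ref{round} gives $n(f_i)\ge n+W$ for $i\notin I$, and
\[\bar\ell_f\equiv y^n\sum_{i\in I}\beta_i(1+y)^{a_i}\pmod{y^{n+W}},\qquad\beta_i\ne0.\]
Let $c$ be the order of vanishing of the sum at $y=0$. Substituting $(1+y)^l-1$ for $y$ shows that $\sum\beta_i(1+y)^{la_i}\equiv0$ modulo $y^c$ for all $l\ge0$. Number the clusters so that $1\in I$. Combining these congruences with the coefficients of $\prod_{i\in I\setminus1}(X-(1+y)^{a_i})$ gives
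\begin{equation}\label{vander}
\beta_1\prod_{i\in I\setminus1}\big((1+y)^{a_1}-(1+y)^{a_i}\big)\equiv0\pmod{y^c}.
\end{equation}
Modulo $p$, the product has order $\sum p^{\val(a_1-a_i)}<rp^J$. Hence $c<rp^J$ and $n(f)=n+c$.

Apply the induction hypothesis, with $W$ in place of $w$, to each non-split $f_i$. For split $f_i$ use a sum of line bundles. Restricting to $P_n$ gives bundles $V_i$ whose classes $o_W(V_i)$ have bounded origin, and vanish for $i\notin I$. Moreover $V_i|P_W=\varphi^j\rho_i$, where $j\ge J_1$ is as large as we wish in terms of $W$. Put
\[V_0=\bigoplus_iH^{a_i}\otimes V_i.\]
Then $o_W(V_0)$ is the sum of the images of the $o_W(V_i)$, so it has bounded origin.

\emph{Step 2: the class $o_c(V_0)$ is $v$-power torsion.} Its $e$-invariant vanishes by \eqref{einv}. If $p$ or $r$ is odd, Lemma~\ref{detect}(1) applies.

Suppose $p=2$, $r$ is even, and $c>0$. Then $|I|\ge2$. Tensoring with a line bundle, we may assume $a_1=0$. The bundles $H^{a_i}\boxtimes\rho_i$ twist the diagram of spectra $\cF_{r_i}\to\cF_r\to K$ over $P_W\times P_W$. This family is classified by a map $P_W\to\operatorname{Map}(P_W,Z)$, with the $\rho_i$ defined on the source. Here $Z$ classifies automorphisms of the diagram over $K$, and its higher homotopy groups have bounded exponent. By Lemma~\ref{mild}(1), we may thus compute as if each $V_i|P_W$ were trivial.

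Let $\zeta=\bigoplus_{i\ne1}r_iH^{a_i}$ and $\zeta_0=\bigoplus_{i\in I\setminus1}H^{a_i}$. A unit vector in the trivial summand gives a fiberwise fibration
\[U(\mathbb C^{r_1-1}\oplus\zeta)\to U(\mathbb C^{r_1}\oplus\zeta)\to S^{2r_1-1}\wedge S^\zeta.\]
Apply $\Phi$. The contributions of the clusters $i\ne1$ come from the fiber. The contribution of the first cluster maps to the base through
\[S^{2r_1-1}\to\Omega^\zeta(S^{2r_1-1}\wedge S^\zeta)\to S^{2r_1-1}\wedge S^\zeta.\]
The second map is evaluation at $0$, which induces multiplication by $\gamma(\zeta)$. So it maps to zero provided that $\gamma(\zeta)o_c(V_1)=0$ after inverting $v$.

The class $\gamma(\zeta_0)o_c(V_1)$ vanishes on $P_1$, and its $e$-invariant is zero by \eqref{vander}. By Lemma~\ref{detect}(1) or (2), its localization is divisible by $t^{c-1}$. Non-split clusters have rank at least $2$, so $\zeta$ contains $\zeta_0$ and at least one more line bundle. The Euler class of that line bundle is divisible by $t$. Hence $\gamma(\zeta)o_c(V_1)=0$ after inverting $v$.

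The localization of $o_c(V_0)$ therefore comes from the odd rank $r-1$. It vanishes by Lemma~\ref{detect}(1).

\emph{Step 3: extending the sum.} Write $o_{c+w}(V_0)=v^bx$ with $x$ in bounded dimension, using a periodicity element modulo a number exceeding $q_0^W$. By Step 2 and Lemma~\ref{uniform}, a bounded power $v^{b_1}$ kills $x|P_c$. So $v^{b_1}x=t^cx'$ with $x'$ in bounded dimension. If $M$ is large, then $b\ge b_1$. By Lemma~\ref{lift}(3), $V_0$ extends to a bundle $V$ on $P_{n+c}=P_{n(f)}$ with $o_w(V)=v^{b-b_1}x'$. This class has bounded origin, and (2) is vacuous once $N\ge J_1$.

We record one more property. If the roots of $f$ lie in $p^{J_1-1}\cO$, then so do the $a_i$. Then $V|P_W$ is a pullback along $\varphi^{J_1-1}$, so $V$ is mild on $P_{w+pk}$.

\emph{Step 4: the case $D(f)\ge J_1$.} After an integer translation, $f=\varphi^lf'$ with $l=D(f)-J_1+1$. The roots of $f'$ lie in $p^{J_1-1}\cO$, and $D(f')=J_1-1$. By Lemma~\ref{round}, $k\mid n(f')$ and $n(\varphi^jf')=p^jn(f')$ for all $j$.

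If $n(f')>M$, apply Steps 1--3 to $f'$ and put $j'=0$. Otherwise apply Proposition~\ref{catch} with $w_*=w+pk$, which realizes $\varphi^{j'}f'$ for some $j'\le j_*$. In the second case $l\ge j_*$ if $N$ is large, and the dimension $n(\varphi^{j'}f')$ is bounded. In both cases we have a bundle on $P_{n(\varphi^{j'}f')}$ that is mild on $P_{w+pk}$ and whose class $o_w$ has bounded origin.

Apply Proposition~\ref{frob} a further $l-j'$ times. Each application preserves mildness on $P_{w+pk}$. On $P_n$ it turns a class $v^bx$ into
\[\theta^{n/k}\varphi(v^bx)=v^{b+n/k}\,U^{n/k}\varphi x.\]
Since $U$ has dimension $0$, the origin does not grow. We arrive at a bundle on $P_{n(f)}$ satisfying (1).

Finally, take $N\ge J_1+j_*$, and suppose the roots of the original $f$ lie in $p^{N+j}\cO$. Then Proposition~\ref{frob} was applied at least $j$ times, and the translation was by a multiple of $p^j$. This proves (2).
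\end{proof}

\appendix

\section{Denominators in the Schwarzenberger conditions}\label{appA}

\begin{proof}[Proof of Lemma~\ref{round}]
Put $C=r(r+1)/2$. Let $f$ be non-split with roots in $p^J\cO$, where $J$ is a large constant. Put $n=n(f)$. We first show that
\begin{equation}\label{depth}
\val a_k\ge-C-(k-n)/4\qquad(k\ge n).
\end{equation}
For $k\ge3n/2$ this follows from \eqref{crude}. So we work modulo $y^{\lceil3n/2\rceil}$.

Let $\sigma=(\sigma_1,\dots,\sigma_r)$ be the elementary symmetric functions of $\lambda_i=(1+y)^{\delta_i}$, so that $\sigma_1=\ell_f$. Modulo $y^n$ they are the exterior powers of $\ell_f\in K^0(P_n)$, hence integral. Write $\sigma=\sigma'+\tau$, with $\sigma'$ integral and $\tau$ divisible by $y^n$.

There is an integer polynomial map $F$ with $F(\sigma(\lambda))=\sigma(\lambda^p)$. We have
\[\varphi\sigma=F(\sigma)\equiv F(\sigma')+F'(\sigma')\tau.\]
Since $\varphi y\in(p,y^p)$, the series $p^{-d}(\varphi y)^k$ is integral modulo $y^{p(k-d)}$. By \eqref{crude}, $\varphi\sigma$ is therefore integral in our range. So $\Delta\tau$ is integral, where $\Delta=\det F'(\sigma')$. The chain rule gives
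\[\det F'(\sigma)=p^r\prod_i\lambda_i^{p-1}\prod_{i<j}\frac{\lambda_i^p-\lambda_j^p}{\lambda_i-\lambda_j}.\]
For large $J$ it follows that $\Delta\equiv p^C$ modulo $(p^{C+1},y^{4C})$. Hence $p^{Ci}\tau$ is integral below degree $n+4Ci$, for each $i$. This proves \eqref{depth}.

Let $g$ be the sum of the terms of $\ell_f$ with $n\le k<n+4C+4$, and put $E=2C$. By \eqref{depth}, $p^Eg$ is integral. Put $\pi=\varphi^jy$, which is congruent to $y^{p^j}$ mod $p$. The later terms have $k+\val a_k\ge n+E+3$, so
\begin{equation}\label{head}
\bar\ell_{\varphi^jf}\equiv g(\pi)\pmod{y^{p^j(n+E+3)}}.
\end{equation}

Next, $g(\pi)$ has a non-integral coefficient below degree $p^j(n+E)$. Otherwise $p^Eg(\pi)$ would lie in $(p^E,y^{p^j(n+E)})\subset(p^E,\pi^{n+1})$. As $\Z_p[[y]]$ is free over $\Z_p[[\pi]]$, this would force $a_n\in\Z_p$.

Finally, $(1+y)^{p^{E+i}}\equiv(1+y^{p^i})^{p^E}$ modulo $p^E$. So for $j=E+i$, the class of $g(\pi)$ modulo $\Z_p[[y]]$ is $G(y^{p^i})$, where $G$ is independent of $i$. Let $\beta y^\lambda$ be the leading term of $G$; we have just seen that $\lambda<p^E(n+E)$. By \eqref{head},
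\[\bar\ell_{\varphi^{E+i}f}\equiv\beta y^{\lambda p^i}\pmod{y^{(\lambda+1)p^i}}\qquad\text{for all }i\ge0.\]
The lemma follows, with $J_0=J+E$.
\end{proof}

\section{Euler classes modulo prime powers}\label{appB}

We prove Proposition~\ref{euler}. Classes twisted by complex bundles commute. We repeatedly use the following fact: in a commutative ring where $p$ and $x$ are nilpotent, $(z+x)^{p^l}=z^{p^l}$ for large $l$.

\begin{proof}[Proof of (1) for one modulus]
A class on $P$ is divisible by $t^u$ exactly when it vanishes on $P_u$. For odd $p$, we have $\pi_iR_p=0$ for $0<i<2p-3$. So the mod $p$ class $\epsilon|P_p$ is detected in mod $p$ cohomology, where it is zero. This gives (1) for $q=p$ and $k=1$.

For $p=2$, write $\epsilon=t\tau$, where $\tau\colon S^H\to S^{H^2}$ is the squaring map. It has Adams filtration at least $1$. Let $X$ be the Thom spectrum of $4H-4H^2$ over $P_4$. This bundle is spin with $p_1/2=-6$. So the $4$-cell of $X$ is attached to $S^0\vee S^2$ by $(\pm6\nu,\eta)$. Since $12\nu=\eta^3$ and $\pi_5^s=0$, the map $(2,\eta^2)$ extends to $x\colon X\to S^0$.

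The class $\tau^4-8x$ has degree $0$ on the bottom cell and Adams filtration at least $4$. The Adams $E_2$-term of the sphere vanishes in stems $2,4,6$ above filtration $2$, so this class is zero. Hence $\tau^4$ is divisible by $t^4$ mod $8$. This gives (1) for $q=8$ and $k=4$.
\end{proof}

\begin{proof}[Proof of (1) for all moduli]
It suffices to pass from $q$ to $q^2$. As $\delta$ is a derivation, replacing $\theta$ by $\theta^q$ and $k$ by $kq$ makes $\delta\theta=0$. This also holds for $q=3$, since $\delta\theta$ comes from the sphere. The cofiber sequence $R_q\xrightarrow{j}R_{q^2}\to R_q$ then gives a lift $\theta'$ of $\theta$, and $\epsilon^k=t^{pk}\theta'+j(z)$ for some $z$.

Consider the product $R_q\wedge R_q\to R_{q^2}$ of $j$ with itself. It vanishes on $S^0\wedge R_q$ and on $R_q\wedge S^0$, because $qj=0$. Since $q\pi_1R_{q^2}=0$, it factors through the top cell, by a class $\chi\in\pi_2R_{q^2}$. This group is zero for odd $p$ and is killed by $4$ for $p=2$. So the image of $\chi$ in $MU_*/q^2$ is nilpotent, and $\chi$ is nilpotent \cite{HS}. Thus $j(z)^2=\pm\chi(\partial z)^2$ is nilpotent. Taking a high $p$-power gives (1) modulo $q^2$, with zero Bockstein.
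\end{proof}

\begin{proof}[Proof of (2) and of the last assertion]
We may replace $\theta$ by any $p$-power. For large $k$ we have $((1+y)^p-1)^k\equiv y^{pk}$ mod $q$. So the $K$-theory image of $\theta$ is the Thom class, which proves (2).

For large $k$, the bundle $kH^p-pkH$ is $p$-locally stably fiber homotopy trivial on $P_w$. Let $U$ be a Thom class in cohomotopy. Then $\theta U^{-1}-v$ vanishes at the base point, so it is nilpotent on $P_w$. A further $p$-power gives $\theta=vU$.
\end{proof}

\begin{proof}[Proof of (3)]
Write $R=R_q$, and let $C_b$ be the cofiber of $v^b$ on $R$. Then $C_1$ has type $2$. By \cite{HS}, there is an integer $\kappa$ such that $v^\kappa\colon S^{2d\kappa}\to R$ is null after smashing with $C_1$.

Regard this map as a filtered spectrum, with $R$ in filtration $0$ and the sphere in filtration $1$. Its $N$-th smash power is a filtration $\cdots\to F^1\to F^0=R^{\wedge N}$. After smashing with $C_1$, each factor may be replaced in turn by one whose structure map is zero. So every map $F^{i+1}\to F^i$, $i\ge0$, is null after smashing with $C_1$. Since $C_b$ is built from $b$ shifts of $C_1$, the map $F^b\to F^0$ is null after smashing with $C_b$.

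The class $\theta^\kappa$ is a map from a Thom spectrum over $P_w$ to $R$, equal to $v^\kappa$ on the bottom cell. Take $N=w+b$. A cellular diagonal $P_w\to P_w^N$ lands where at least $b$ coordinates are the base point. Hence $\theta^{\kappa N}$ factors through $F^b\to R^{\wedge N}\to R$, and is null after smashing with $C_b$. By associativity, the product of $R$ induces a map $C_b\wedge R\to C_b$ compatible with $R\to C_b$. So $\theta^{\kappa N}$ maps to zero in $C_b$, and is divisible by $v^b$.
\end{proof}

\end{document}
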